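# The blocks of GL₂(ℚₚ) for every prime p, and integral invariant theory of local Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paškūnas and Tung proved that each block of locally finite representations of $\mathrm{GL}_2(\mathbb Q_p)$ is finite over a Galois pseudodeformation ring $R$. We prove, for every $p$ including $p=2$, that the centre of the block is exactly $R$ and that the ring governing the block is Cohen–Macaulay over $R$. We also give a closed formula for the block in terms of the Cayley–Hamilton algebra. The Galois-theoretic input holds for every $p$-adic field and every dimension: the pseudodeformation ring and the Cayley–Hamilton algebra equal, integrally, the invariants and matrix covariants of the space of representations.

## 1. Introduction

### 1.1 Notation

Let $L/\mathbb Q_p$ be finite, with integers $\mathcal O$, uniformiser $\varpi$ and residue field $k$. Let $F/\mathbb Q_p$ be finite, with absolute Galois group $\Gamma$. Let $\bar\rho:\Gamma\to \mathrm{GL}_d(k)$ be a direct sum of continuous absolutely irreducible representations.

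- $\tilde R$ is the universal deformation ring of the determinant law of $\bar\rho$, with universal law $D$ [Ch].
- $\tilde E=\tilde R[[\Gamma]]/\mathrm{CH}(D)$ is the largest Cayley–Hamilton quotient. It is finite over $\tilde R$ [WE, Prop. 3.6].
- $\tilde A$ is the finite type $\tilde R$-algebra carrying the universal homomorphism $\tilde E\to M_d(\tilde A)$ compatible with $D$. The group $\mathbf G=\mathrm{GL}_{d,\mathcal O}$ acts on it by conjugation.

These are algebras over the universal deformation ring $\Lambda$ of the character $\det\bar\rho$. A lift $\psi:\Gamma\to\mathcal O^\times$ of $\det\bar\rho$ gives a map $\Lambda\to\mathcal O$. Let $R,E,A$ be the base changes along this map, and let $\mathfrak m$ be the maximal ideal of $R$.

Let $G=\mathrm{GL}_2(\mathbb Q_p)$ and fix a central character $\zeta$. When discussing $G$ we take $F=\mathbb Q_p$, $d=2$ and $\psi=\zeta\varepsilon$. Here $\varepsilon$ is the cyclotomic character, with reduction $\omega$.

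The representation $\bar\rho$ determines a block $\mathfrak B$ of smooth locally finite $\mathcal O$-torsion representations of $G$ with central character $\zeta$. After extending scalars, every block is a finite product of such blocks [PT, §6.4]. Let $\mathfrak C$ be the Pontryagin dual category, $Z_{\mathfrak B}$ its centre, and $\check{\mathbf V}$ Colmez's functor, normalised as in [PT]. For an irreducible $\pi\in\mathfrak B$, let $P_\pi$ be the projective envelope of $\pi^\vee$. Put
$$P=\bigoplus_{\pi\in\mathfrak B}P_\pi,\qquad P'=\bigoplus_{\pi\text{ not a character}}P_\pi,\qquad P''=\bigoplus_{\pi\text{ not a twist of }\mathrm{Sp}}P_\pi,$$
where $\mathrm{Sp}$ is the Steinberg representation. Put $E_{\mathfrak B}=\mathrm{End}(P)$ and $E'=\mathrm{End}(P')$. Then $\mathfrak C$ is equivalent to the category of pseudocompact right $E_{\mathfrak B}$-modules.

The block is *exceptional* if $p\le3$ and $\bar\rho=\chi\oplus\chi\omega$. It then consists of characters and twists of $\mathrm{Sp}$, so $P=P'\oplus P''$.

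### 1.2 Previously known results

Paškūnas [P13, P16] computed $E_{\mathfrak B}$ and proved $Z_{\mathfrak B}=R$ for the non-exceptional blocks.

For all blocks, Paškūnas–Tung [PT, Thms. 1.2–1.4] constructed a map $R\to Z_{\mathfrak B}$ making $E_{\mathfrak B}$ finite over $R$. They showed that it is an isomorphism after inverting $p$, is surjective for $p>2$, and has cokernel killed by $2$ for $p=2$. In [PT, §1.2] they predict that $R\cong Z_{\mathfrak B}$ and that $E$ has no $\mathcal O$-torsion, and they pose the problem of computing $E_{\mathfrak B}$ for the exceptional blocks.

For $p=3$, the isomorphism $R\cong Z_{\mathfrak B}$ follows from Böckle–Iyengar–Paškūnas [BIP]. Dowd [Dow], extending the results of [JNW, DEG] for $p\geq5$, identified $E_{\mathfrak B}^{\rm op}$ for $p=3$ with the endomorphism ring of a sheaf on the stack of Galois representations, without computing either ring explicitly. I know of no solution to these problems for the exceptional block at $p=2$.

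For general $F$ and $d$, the map $\tilde R\to\tilde A^{\mathbf G}$ induces an adequate homeomorphism. It is an isomorphism after inverting $p$, or when $\bar\rho$ is multiplicity free [BC], [WE, Thm. 2.20]. The scalar case with $F=\mathbb Q_p$, $d=2$ and $p\ge5$ is treated in [JNW], and that argument also works for $p=3$ [Dow].

### 1.3 New results

**Theorem 1.** *Let $p$ be any prime and $\mathfrak B$ any block as above.*

**(a)** *The algebra $E$ is $\mathcal O$-torsion free. The maps $R\to Z_{\mathfrak B}$ and $E\to\mathrm{End}_{E'}(\check{\mathbf V}P')$ of [PT] are isomorphisms.*

**(b)** *The ring $R$ is a normal Cohen–Macaulay domain of dimension $4$, and $E_{\mathfrak B}$ is a maximal Cohen–Macaulay $R$-module. Thus $E_{\mathfrak B}$ is finite free over every Noether normalisation $\mathcal O[[x_1,x_2,x_3]]\subset R$.*

**(c)** *Let $\mathcal K=\mathrm{Frac}\,R$. Then $E$ is an order in the quaternion algebra $E_{\mathcal K}$. Let $\mathfrak c\subset E$ be the ideal generated by commutators, and put*
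$$E^\dagger=\{x\in E_{\mathcal K}:\mathrm{tr}(xE)\subset R\}\cong\mathrm{Hom}_R(E,R).$$
*Then $\mathfrak C$ is equivalent to the category of pseudocompact left modules over the ring*
$$\mathcal E=\begin{pmatrix}E&E^\dagger\\ \mathfrak c&E\end{pmatrix}\subset M_2(E_{\mathcal K}).$$
*If $\bar\rho$ is reducible, then $\check{\mathbf V}P''\cong E^\dagger$ and $\mathrm{End}(P'\oplus P'')^{\rm op}\cong\mathcal E$. In particular, $E_{\mathfrak B}^{\rm op}\cong\mathcal E$ for the exceptional blocks.*

All three parts are new for the exceptional block at $p=2$. To my knowledge the formula in (c) is also new for $p=3$. We do not construct a categorical embedding as in [JNW, Dow] for $p=2$.

**Theorem 2.** *Let $p,F,d,\bar\rho,\psi$ be arbitrary.*

**(a)** *We have $\tilde R=\tilde A^{\mathbf G}$ and $\tilde E=M_d(\tilde A)^{\mathbf G}$. The modules $\tilde A$ and $M_d(\tilde A)$ have no higher $\mathbf G$-cohomology.*

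**(b)** *The rings $\tilde R$ and $\tilde E$ are flat over $\Lambda$, and (a) also holds for $R,E,A$. In particular, $\tilde R,\tilde E,R,E$ are $\mathcal O$-torsion free.*

**(c)** *Both $R$ and $R/\varpi$ are normal domains, and $\dim R=1+(d^2-1)[F:\mathbb Q_p]$.*

The use of good filtrations in Theorem 2 is inspired by [JNW] and by the theorem of Fargues–Scholze on excursion algebras for $\ell\ne p$ [FS, Ch. VIII]. The first step of §5 adapts an argument from [P15]. The resolution in §6 is modelled on those in [P13] for $p\ge5$. Depth is also used to identify homomorphisms between projectives in [Dow].

## 2. Invariants of matrices

Let $S_n=\mathcal O[M_d^n]$, with generic matrices $X_1,\dots,X_n$. Put $C_n=S_n^{\mathbf G}$ and $T_n=M_d(S_n)^{\mathbf G}$. For a determinant law $D$, write $D(1+ta)=\sum\sigma_i(a)t^i$. We use four known results.

- **(I1)** [Don] The module $S_n$ has a good filtration, so $H^i(\mathbf G,S_n)=0$ for $i>0$. The algebra $C_n$ is finitely generated, and is generated by the $\sigma_i(w(X))$ for words $w$.
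- **(I2)** (Vaccarino; see [Ch, Thm. 1.15].) The law $\det:\mathcal O\langle x_1,\dots,x_n\rangle\to C_n$ is the universal multiplicative polynomial law of degree $d$ from the free algebra to a commutative $\mathcal O$-algebra.
- **(I3)** [Ses, Thm. 3] For a reductive group acting on an affine scheme of finite type over a noetherian base, the quotient map sends closed invariant subsets to closed subsets.
- **(I4)** [vdK, Thm. 1.1, Cor. 1.2] Over a noetherian base, let $Q$ be a finitely generated equivariant module over a finitely generated $\mathrm{GL}_d$-algebra with a good filtration. Then $H^i(\mathrm{GL}_d,Q)=0$ for $i\gg0$.

The map $f\mapsto\mathrm{tr}(fX_{n+1})$ identifies $T_n$ with the part of $C_{n+1}$ of degree one in $X_{n+1}$. By (I1), $T_n$ is therefore finite over $C_n$, and is spanned over $C_n$ by words in the $X_i$.

The next lemma is a form of Zubkov's theorem on matrix identities. We deduce it from (I2).

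**Lemma 2.1.** *Let $(\mathcal A,D)$ be a Cayley–Hamilton algebra of degree $d$ over a commutative $\mathcal O$-algebra $C$, and let $e_1,\dots,e_n\in\mathcal A$. There are compatible homomorphisms $C_n\to C$ and $T_n\to\mathcal A$ which send $X_i$ to $e_i$ and commute with the $\sigma_j$.*

*Proof.* The map $C_n\to C$ is given by (I2). We must show that a relation $\sum c_w w(X)=0$, with $c_w\in C_n$, implies $\sum c_ww(e)=0$.

Put $a^\#=\sum_{i=0}^{d-1}(-1)^i\sigma_{d-1-i}(a)a^i$. Then $aa^\#=a^\#a=D(a)$ after any base change. Also $(aa')^\#=a'^\#a^\#$. Indeed, this holds after multiplication by $D(aa')$. Replacing $a,a'$ by $a+t,a'+t$ makes that factor a monic polynomial in $t$, so it can be cancelled.

Form the square-zero extensions $\mathcal A'=\mathcal A\oplus(\mathcal A\otimes_C\mathcal A)$ and $C'=C\oplus\mathcal A$. The second is commutative. Define a polynomial law $D':\mathcal A'\to C'$ of degree $d$ by
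$$D'\Big(a,\sum b\otimes c\Big)=\Big(D(a),\sum c\,a^\#b\Big).$$
It is multiplicative, because
$$c'(aa')^\#ab'+ca'(aa')^\#b=D(a)\,c'a'^\#b'+D(a')\,ca^\#b .$$
Apply (I2) to the elements $e_1,\dots,e_n,1\otimes1$. This gives a map $C_{n+1}\to C'$ which extends $C_n\to C$ and sends $\mathrm{tr}(w(X)X_{n+1})$ to $(0,w(e))$. Applying it to $\sum c_w\mathrm{tr}(w(X)X_{n+1})=0$ gives the required relation.

The two determinant laws agree on $C_n\langle x_1,\dots,x_n\rangle$, which surjects onto $T_n$. This gives compatibility with the $\sigma_j$. ∎

Call a $\mathbf G$-module $Q$ *stably acyclic* if $H^i(\mathbf G,Q\otimes S_r)=0$ for all $i>0$ and $r\ge0$. Fix $m$, and let $W$ be the degree one part of $S_m$, so that $S_m=\mathrm{Sym}\,W$. Let $S_m^+$ be the augmentation ideal.

The modules $\mathrm{Sym}^aW$, $S_m^+$ and $M_d(\mathcal O)$ are direct summands of $S_m$ or $S_1$. Tensoring with them therefore preserves stable acyclicity.

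**Lemma 2.2.** *Let $Q$ be stably acyclic, and let*
$$\cdots\to Q\otimes\textstyle\bigwedge^2W\to Q\otimes W\to Q\to Q'\to0$$
*be an exact sequence of $\mathbf G$-modules. Then $Q'$ is stably acyclic, and the maps $Q^{\mathbf G}\to Q'^{\mathbf G}$ and $M_d(Q)^{\mathbf G}\to M_d(Q')^{\mathbf G}$ are surjective.*

*Proof.* We claim that for every stably acyclic $Q$,
$$H^i(\mathbf G,Q\otimes\textstyle\bigwedge^jW)=0\qquad(i\ge j\ge1).\tag{1}$$
Use the $\mathcal O$-split exact Koszul sequence
$$0\to\textstyle\bigwedge^jW\to\bigwedge^{j-1}W\otimes \mathrm{Sym}^1W\to\cdots\to\mathrm{Sym}^jW\to0.$$
It reduces (1) to the vanishing of $H^{i-a+1}(\mathbf G,Q\otimes\mathrm{Sym}^aW\otimes\bigwedge^{j-a}W)$ for $1\le a\le j$. We have $i-a+1>j-a$. So the vanishing follows by induction on $j$ when $a<j$, and from stable acyclicity when $a=j$.

The kernel of $Q\to Q'$ has a finite left resolution with $Q\otimes\bigwedge^jW$ in position $j-1$. By (1) and dimension shifting, this kernel has no higher cohomology. The same argument applies after tensoring with any $S_r$ or with $M_d(\mathcal O)$. The lemma follows. ∎

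## 3. Proof of Theorem 2

Let $R^\square$ be the framed deformation ring of $\bar\rho$, and $R^{\square,\psi}$ its quotient with determinant $\psi$. Put $f=[F:\mathbb Q_p]$. We use the following from [BIP, Thms. 1.1, 1.2, 1.5].

> **(BIP)** The ring $R^\square$ has dimension $1+d^2(1+f)$ and is flat over $\Lambda$. The rings $R^{\square,\psi}$ and $R^{\square,\psi}/\varpi$ are normal complete intersections, and $\dim R^{\square,\psi}=1+(d^2-1)(1+f)$.

These properties descend along finite extensions of $L$, so no largeness assumption on $L$ is needed.

### Step 1. A presentation of Γ

The group $\Gamma$ has finitely many topological generators $\gamma_1,\dots,\gamma_n$ [NSW, 7.4.1]. Let $\Phi\to\Gamma$ be the corresponding surjection from a free profinite group, with kernel $\Phi_0$. Let $\bar\Phi_0$ be the maximal elementary abelian pro-$p$ quotient of $\Phi_0$.

For a finite $\mathbb F_p[[\Gamma]]$-module $V$, there is an exact sequence
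$$0\to H^1(\Gamma,V)\to H^1(\Phi,V)\to\mathrm{Hom}_\Gamma(\bar\Phi_0,V)\to H^2(\Gamma,V)\to0 .$$
The local Euler characteristic formula gives $\dim\mathrm{Hom}_\Gamma(\bar\Phi_0,V)=m\dim V$, where $m=n-1-f$. Hence $\bar\Phi_0$ and $\mathbb F_p[[\Gamma]]^m$ have isomorphic cosocles. By Nakayama's lemma, $\bar\Phi_0$ is generated by the images of $m$ elements $r_1,\dots,r_m\in\Phi_0$.

A pro-$p$ group with trivial Frattini quotient is trivial. Therefore:

> **(∗)** A continuous homomorphism from $\Phi$ to a profinite group factors through $\Gamma$ if it kills the $r_j$ and maps $\Phi_0$ into a pro-$p$ group.

### Step 2. Equations for $\tilde A$

Let $x_0=(\bar\rho(\gamma_i))_i\in M_d^n(k)$, and let $\hat C$ be the completion of $C_n$ at the image of $x_0$. Put $\hat S=S_n\otimes_{C_n}\hat C$ and $\hat T=T_n\otimes_{C_n}\hat C$. By flat base change, $\hat S$ is stably acyclic, $\hat S^{\mathbf G}=\hat C$, and $M_d(\hat S)^{\mathbf G}=\hat T$.

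The algebra $\hat T$ is finite over $\hat C$, hence profinite. By Cayley–Hamilton, its elements of unit determinant are units. So the $X_i$ define a continuous homomorphism $\rho:\Phi\to\hat T^\times$.

For the same reason, the kernel of evaluation at $x_0$, $\hat T\to M_d(k)$, lies in the Jacobson radical. Hence $\rho(\Phi_0)$ is pro-$p$, and the simple $\hat T$-modules are the constituents of $\bar\rho$.

Lemma 2.1, applied to the $\gamma_i\in\tilde E$, gives maps
$$\hat C\to\tilde R,\qquad \hat T\to\tilde E.\tag{2}$$
The second carries $\rho$ to the natural map $\Phi\to\Gamma\to\tilde E^\times$. Both have closed image. The ring $\tilde R$ is topologically generated by the $\sigma_i(\gamma)$ with $\gamma\in\Gamma$ [Ch, Cor. 1.14]. So both maps in (2) are surjective.

Let $\mathfrak a\subset\hat S$ be generated by the $md^2$ entries of the matrices $\rho(r_j)-1$. We claim that
$$\tilde A=\hat S/\mathfrak a.$$
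The universal representation and (2) give a surjection $\hat S\to\tilde A$ which kills $\mathfrak a$.

Conversely, let $\bar C$ and $\bar T$ be the images of $\hat C$ and $\hat T$ in $\hat S/\mathfrak a$ and $M_d(\hat S/\mathfrak a)$. By (∗), $\rho$ induces a continuous map $\Gamma\to\bar T^\times$. Its determinant law is a continuous $\bar C$-valued deformation of that of $\bar\rho$. We obtain successively $\tilde R\to\bar C$, then $\tilde E\to\bar T$, then $\tilde A\to\hat S/\mathfrak a$.

The composite $\hat S\to\tilde A\to\hat S/\mathfrak a$ is the quotient map. This is checked on the entries of the $X_i$ and on the topological generators $\sigma_i(w(X))$ of $\hat C$. The claim follows.

### Step 3. The Koszul complex is exact

We use the following principle several times.

> **(∗∗)** Every nonempty closed $\mathbf G$-stable subset of $\mathrm{Spec}\,\hat S$ contains $x_0$. In particular, a finitely generated equivariant $\hat S$-module vanishes if its completion at $x_0$ does.

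Indeed, by (I3) such a subset meets the fibre over the closed point of $\mathrm{Spec}\,\hat C$. By Brauer–Nesbitt, a geometric point of that fibre is a tuple with semisimplification $x_0$. Its orbit closure therefore contains $x_0$.

The completion of $\hat S$ at $x_0$ is the framed deformation ring of $\bar\rho|_\Phi$, which is regular of dimension $1+nd^2$. By (∗), its quotient by $\mathfrak a$ is $R^\square$. By (BIP), this quotient has dimension $1+(n-m)d^2$. So the $md^2$ generators of $\mathfrak a$ form a regular sequence in the completion.

These generators define an equivariant map $\phi:W\to\hat S$. Applying (∗∗) to Koszul homology shows that the Koszul complex $\hat S\otimes\bigwedge^\bullet W$ of $\phi$ resolves $\tilde A$. By Lemma 2.2, $\tilde A$ is stably acyclic and the maps
$$\hat C\to\tilde A^{\mathbf G},\qquad\hat T\to M_d(\tilde A)^{\mathbf G}\tag{3}$$
are surjective.

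### Step 4. The kernels

The maps (3) factor through the surjections (2). To prove (a), it remains to show that their kernels $\mathfrak a^{\mathbf G}$ and $M_d(\mathfrak a)^{\mathbf G}$ are killed by (2).

Write $Y_1,\dots,Y_m$ for the generic matrices of $S_m$. Consider the Koszul complexes of the map $w\mapsto w-\phi(w)$ on the three $\hat S\otimes S_m$-modules in
$$0\to\hat S\otimes S_m^+\to\hat S\otimes S_m\to\hat S\to0 .$$
The middle complex resolves $\hat S$, through the substitution $\mathrm{ev}:Y_j\mapsto\rho(r_j)-1$. The right complex resolves $\hat S/\mathfrak a$, by Step 3. Hence the left complex resolves $\mathfrak a$, through $\mathrm{ev}$.

Apply Lemma 2.2 with $Q=\hat S\otimes S_m^+$. It shows that $\mathfrak a^{\mathbf G}$ and $M_d(\mathfrak a)^{\mathbf G}$ are the images under $\mathrm{ev}$ of the parts of positive $Y$-degree in $\hat C\otimes_{C_n}C_{n+m}$ and $\hat C\otimes_{C_n}T_{n+m}$.

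By (I1), those parts are spanned by products containing a factor $w(X,Y)$ or $\sigma_i(w(X,Y))$, where $i\ge1$ and the word $w$ involves some $Y_j$. For such a word, $\mathrm{ev}(w)\in\hat T$ maps to $0$ in $\tilde E$. Since (2) commutes with $\sigma_i$, the element $\sigma_i(\mathrm{ev}(w))$ maps to $0$ in $\tilde R$. This proves (a).

### Step 5. Fixing the determinant

Let $Q$ be a finitely generated $\Lambda$-module. The completion of $\mathrm{Tor}_1^\Lambda(\tilde A,Q)$ at $x_0$ is $\mathrm{Tor}_1^\Lambda(R^\square,Q)=0$. By (∗∗), $\tilde A$ is flat over $\Lambda$.

Let $\mathcal M$ be $\tilde A$ or $M_d(\tilde A)$, and let $Q_j$ be the $j$-th minimal syzygy of $Q$. Flatness and (a) give
$$H^i(\mathbf G,\mathcal M\otimes_\Lambda Q)\cong H^{i+j}(\mathbf G,\mathcal M\otimes_\Lambda Q_j)\qquad(i\ge1).$$
By class field theory, $\Lambda$ is a power series ring over the group algebra of the cyclic group $\mu_{p^\infty}(F)$. It is therefore a hypersurface ring. So the $Q_j$ are eventually periodic [Eis, Thm. 6.1], and fall into finitely many isomorphism classes. By (I4), applied over the algebra $\tilde R\otimes_{\mathcal O}S_n$, the right side vanishes for $j\gg0$.

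Thus $Q\mapsto(\mathcal M\otimes_\Lambda Q)^{\mathbf G}$ is exact, and so it equals $\mathcal M^{\mathbf G}\otimes_\Lambda Q$. This proves (b). It also gives $R/\varpi=(A/\varpi)^{\mathbf G}$.

### Step 6. Normality

Let $A_1$ be $A$ or $A/\varpi$. It is excellent, so its non-normal locus is closed. This locus is $\mathbf G$-stable and misses $x_0$, by (BIP). By (∗∗) it is empty.

Every connected component of $\mathrm{Spec}\,A_1$ is $\mathbf G$-stable and so contains $x_0$. Hence $A_1$ is a normal domain, and so is $A_1^{\mathbf G}=A_1\cap\mathrm{Frac}(A_1^{\mathbf G})$.

Finally, $\dim\tilde R/\varpi=1+d^2f$ by [BJ, Thm. 5.5.1], and $\dim\Lambda/\varpi=1+f$. Flatness gives the dimension of $R$. ∎

## 4. The quaternion order and the centre

From now on $F=\mathbb Q_p$ and $d=2$. By Theorem 2, $R$ is a normal domain of dimension $4$. Since $A$ is a domain, $E\subset M_2(A)$ is torsion free over $R$.

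Let $B$, $T$, $Z$ be the upper triangular subgroup, the diagonal torus and the centre of $G$. Let $K=\mathrm{GL}_2(\mathbb Z_p)$. We use the following facts, all valid for every $p$.

- **(P1)** The map $\mathcal O[[\Gamma]]\to E$ is surjective. The functor $\check{\mathbf V}$ is exact and $R$-linear, from $\mathfrak C$ to compact left $E$-modules. It is defined by inverse limits from objects of finite length. It sends the dual of a mod $p$ principal series to a one-dimensional representation. [PT, Prop. 3.1, §4.4, Thms. 1.2, 1.4]
- **(P2)** The module $\check{\mathbf V}P'$ is free over $E'$, of rank $1$ if $\bar\rho$ is reducible and of rank $2$ otherwise. The ring $\mathrm{End}_{E'}(\check{\mathbf V}P')$ is the maximal $\mathcal O$-torsion free quotient of $E$. The centre of $E'$ is $Z_{\mathfrak B}$. [PT, Prop. 4.18 and its proof, Thm. 6.13, Cor. 6.15]
- **(P3)** The functor $\check{\mathbf V}$ induces an isomorphism $E_{\mathfrak B}\cong\mathrm{End}^{\rm cont}_E(\check{\mathbf V}P)$. [PT, Prop. 4.15, proof of Cor. 4.16, Prop. 4.17]
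- **(P4)** The ring $E_{\mathfrak B}$ is finite over $R$, and $P/\mathfrak mP$ has finite length. [PT, Cors. 6.4, 6.7]
- **(P5)** With the central character fixed, injective locally finite $k$-representations of $G$ are injective as smooth representations of $G$ and of $KZ$ [P13, Prop. 5.16], [EP, Cor. 3.10]. The object $P$ is $\mathcal O$-torsion free [PT, proof of Thm. 6.13].

Let $\Delta$ be the pro-$p$ completion of $\mathbb Q_p^\times$. The ring $\mathcal O[[\Delta]]$ is reduced, $\mathcal O$-flat and equidimensional of dimension $3$. Put $E^{\rm ab}=E/\mathfrak c$.

**Lemma 4.1.** *We have $E^{\rm ab}\cong\prod_\chi\mathcal O[[\Delta]]$, where $\chi$ runs over the distinct one-dimensional constituents of $\bar\rho$.*

*Proof.* By (P1), $E^{\rm ab}$ is a quotient of $\mathcal O[[\Gamma^{\rm ab}]]$. Its simple modules are constituents of $\bar\rho$, by Step 2. So it is a quotient of $\prod_\chi R_\chi$, where $R_\chi\cong\mathcal O[[\Delta]]$ is the universal deformation ring of $\chi$.

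Let $\chi^u$ be the universal character. The representation $\chi^u\oplus\psi(\chi^u)^{-1}$ gives a map $R\to R_\chi$ and an action of $E$. Projection to the first summand gives $E\to R_\chi$. These maps provide the inverse. ∎

**Lemma 4.2.** *The algebra $E_{\mathcal K}$ is a quaternion algebra. Let $\mathfrak p$ be a height one prime of $R$, and let $V$ be the strict henselisation of $R_{\mathfrak p}$. There is a unit $\Pi$ of $E\otimes_R\mathrm{Frac}\,V$ such that*
$$\mathfrak c_V=\Pi E_V=E_V\Pi,\qquad E^\dagger_V=\Pi^{-1}E_V .$$

*Proof.* At a prime outside the support of $E^{\rm ab}$, the law $D$ is absolutely irreducible. There $E$ is Azumaya of rank $4$, with reduced norm $D$ [Ch, Thms. 2.12, 2.22, Cor. 2.23]. By Lemma 4.1 the support has dimension at most $3$, so this applies at the generic point. It also gives the formulas, with $\Pi=1$, when $\mathfrak p$ is outside the support.

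Suppose that $\mathfrak p$ is in the support. The primes of $E^{\rm ab}$ above $\mathfrak p$ have dimension $3$, so they are minimal. Hence $E^{\rm ab}_{\mathfrak p}$ is a product of fields of characteristic zero. Therefore $E^{\rm ab}_V$ is a product of copies of the residue field $\kappa$ of $V$.

There are at least two copies. Indeed, let $\chi:E_V\to\kappa$ be one projection. Composing it with quaternionic conjugation $a\mapsto\mathrm{tr}(a)-a$ gives another, which equals $\psi\chi^{-1}$ on $\Gamma$. They differ: $\chi$ lies over a generic point of $\mathcal O[[\Delta]]$, so it takes a value on $\Gamma$ transcendental over $L$.

Since $V$ is henselian, $E_V$ therefore contains a nontrivial idempotent. The quaternion algebra splits over $\mathrm{Frac}\,V$. In a suitable basis,
$$E_V=\begin{pmatrix}V&z^aV\\V&V\end{pmatrix},$$
where $z$ is a uniformiser of $V$ and $a\geq1$. The abelianisation of this order is $(V/z^a)^2$, so $a=1$. A direct computation now gives the formulas with $\Pi=\left(\begin{smallmatrix}0&z\\1&0\end{smallmatrix}\right)$. ∎

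**Proof of Theorem 1(a).** By Theorem 2(b) and (P2), we have $E\cong\mathrm{End}_{E'}(\check{\mathbf V}P')$, and $Z_{\mathfrak B}$ is the centre of $E$. That centre lies in $\mathcal K$ and is finite over $R$. Since $R$ is normal, it equals $R$. ∎

Suppose that $\bar\rho$ is irreducible. Then $E=M_2(R)$ and $R$ is the fixed-determinant deformation ring of $\bar\rho$ [Ch, Thm. 2.22]. So $R^{\square,\psi}$ is a power series ring over $R$, and $R$ is Cohen–Macaulay by (BIP). Also $P=P'$, so $E\cong M_2(E_{\mathfrak B}^{\rm op})$, and $\mathcal E=M_2(E)$. Parts (b) and (c) follow in this case.

**For the rest of the paper, $\bar\rho=\chi_1\oplus\chi_2$.** Then $E\cong E'^{\rm op}$, and $\check{\mathbf V}P'\cong E$ as a left $E$-module. The block consists of the irreducible subquotients of $\mathrm{Ind}_B^G\eta$ for $\eta$ in the set
$$\Sigma=\{\chi_1\otimes\chi_2\omega^{-1},\ \chi_2\otimes\chi_1\omega^{-1}\}.$$
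This set has one element if $\chi_1=\chi_2$.

## 5. Proof of Theorem 1(b)

Let $J=(P/\varpi)^\vee$, and let $U$ be a torsion free open pro-$p$ subgroup of $\mathrm{SL}_2(\mathbb Z_p)$.

**Lemma 5.1.** *Some $t\in\mathfrak m$ acts injectively on $P/\varpi$, with quotient $\bar P=P/(\varpi,t)$ projective as a compact $k[[U]]$-module.*

*Proof.* Let $\sigma$ be one of the finitely many irreducible smooth $k$-representations of $KZ$ with central character $\zeta$. Put $M(\sigma)=\mathrm{Hom}_{KZ}(\sigma,J)^\vee$. Representations of finite length are admissible. So $M(\sigma)$ is finite over $R$, by (P4) and Nakayama's lemma.

By [BL, Br], $X=\text{c-Ind}_{KZ}^G\sigma$ is free over its Hecke algebra $k[\mathsf T]$, and $X/gX$ has finite length for each nonzero $g\in k[\mathsf T]$. Any map $X\to J$ has admissible image, so it factors through some $X/gX$.

For $0\ne h\in k[\mathsf T]$, injectivity of $J$ extends this map along $h:X/gX\hookrightarrow X/hgX$. Thus $h$ acts surjectively on $\mathrm{Hom}_G(X,J)$. Dually, $M(\sigma)$ is $k[\mathsf T]$-torsion free. Its submodule $M(\sigma)[\mathfrak m]$ is finite-dimensional and $\mathsf T$-stable, hence zero.

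By prime avoidance, some $t\in\mathfrak m$ is injective on every $M(\sigma)$. The functor $\mathrm{Hom}_{KZ}(-,J)$ is exact by (P5). So $t$ is surjective on $J^U=\mathrm{Hom}_{KZ}(\mathrm{Ind}_{UZ}^{KZ}\zeta,J)$.

Choose a subspace of $J^U$ which $t$ maps isomorphically onto $J^U$. Let $J_1\subset J$ be its injective envelope as a $U$-representation; this exists because $J|_U$ is injective. Then $t|_{J_1}$ is injective, since it is injective on $U$-invariants. Its image is an injective subrepresentation containing $J^U$, so it is all of $J$.

Hence $t:J\to J$ is a split surjection of $U$-representations. Dualising proves the lemma. ∎

**Lemma 5.2.** *For $\pi\in\mathfrak B$, we have $\mathrm{Hom}(\pi^\vee,\bar P)=\mathrm{Ext}^1(\pi^\vee,\bar P)=0$ in the subcategory of $\mathfrak C$ killed by $\varpi$.*

*Proof.* A torsion free $p$-adic analytic pro-$p$ group $H$ is a Poincaré duality group (Lazard, Serre). In particular, $\mathrm{Ext}^i_{k[[H]]}(k,k[[H]])=0$ for $i<\dim H$. For closed $H\subset U$, the module $\bar P$ is a product of copies of $k[[H]]$. So $\mathrm{Ext}^i_{k[[H]]}(k,\bar P)=0$ for $i<\dim H$.

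Let $U_1\subset U$ be open. The restriction of $(\mathrm{Ind}_B^G\eta)^\vee$ to $U_1$ is a finite sum of modules $k[[U_1]]\hat\otimes_{k[[H]]}k$ with $\dim H=2$. So its groups $\mathrm{Ext}^i_{k[[U_1]]}(-,\bar P)$ vanish for $i\le1$. For a character they vanish for $i\le2$. The sequence
$$0\to\mathrm{Sp}^\vee\to(\mathrm{Ind}_B^G1)^\vee\to k\to0$$
then gives vanishing for $i\le1$ for twists of $\mathrm{Sp}^\vee$.

This proves the assertion about Hom. It also shows that an extension of $\pi^\vee$ by $\bar P$ has a unique splitting over each $U_1$. Let $s$ be the splitting over $U$, and let $g\in G$. Then $s$ and $gsg^{-1}$ are both splittings over $U\cap gUg^{-1}$, so they agree. Thus $s$ is $G$-equivariant. ∎

**The module $E_{\mathfrak B}$.** Apply the exact functor $\mathrm{Hom}(P,-)$. The sequence $\varpi,t$ is regular on $E_{\mathfrak B}$, with quotient $Y=\mathrm{Hom}(P,\bar P)$.

By Lemma 5.2, $Y$ has no simple $E_{\mathfrak B}$-submodule. So the finite length submodule $Y[\mathfrak m]$ is zero, and some $u\in\mathfrak m$ is regular on $Y$. The vanishing of $\mathrm{Ext}^1$ shows that $Y/uY$ has no simple submodule either. Hence $\mathrm{depth}_RE_{\mathfrak B}\ge4=\dim R$.

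Thus $E_{\mathfrak B}$ is maximal Cohen–Macaulay. So are $E\cong\mathrm{End}(P')^{\rm op}$ and $\mathrm{Hom}(P',P'')$, which are $R$-module summands of it. Freeness over a Noether normalisation follows from the Auslander–Buchsbaum formula.

**The ring $R$.** The $\bar k$-points of $A/\mathfrak mA$ are representations with semisimplification $\bar\rho$. Each stabilises a line in $\bar k^2$. For a fixed line and a fixed order of the characters, they form a space $Z^1(\Gamma,(\chi_1/\chi_2)^{\pm1})\otimes_k\bar k$. This space has dimension $2+h^2\le3$. Hence $\dim A/\mathfrak mA\le4$.

The ring $R^{\square,\psi}$ is Cohen–Macaulay of dimension $7$, so $\mathfrak mR^{\square,\psi}$ has grade at least $3$. By (∗∗), $\mathrm{Ext}^b_R(k,A)=0$ for $b\le2$. Therefore $H^b_{\mathfrak m}(A)=0$ for $b\le2$.

For $\mathcal M=A$ or $M_2(A)$, Theorem 2 and the Čech complex give a spectral sequence
$$H^a(\mathbf G,H^b_{\mathfrak m}(\mathcal M))\Rightarrow H^{a+b}_{\mathfrak m}(\mathcal M^{\mathbf G}).$$
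It gives $H^i_{\mathfrak m}(R)=0$ for $i\le2$. Using scalar matrices, it also gives
$$H^3_{\mathfrak m}(R)=H^3_{\mathfrak m}(A)^{\mathbf G}\hookrightarrow M_2(H^3_{\mathfrak m}(A))^{\mathbf G}=H^3_{\mathfrak m}(E)=0 .$$
So $R$ is Cohen–Macaulay. ∎

## 6. A two-term projective resolution

Identify $B/Z$ with the affine group $\bar B=\mathbb Q_p\rtimes\mathbb Q_p^\times$, by $\mathrm{diag}(a,d)\mapsto a/d$. Let $\mathcal S=C_c^\infty(\mathbb Q_p,k)$, with its natural action of $\bar B$.

**Lemma 6.1.** *Let $\theta:\mathbb Q_p^\times\to k^\times$ be a smooth character. Inflate $Y=\theta\otimes C^\infty(\Delta,k)$ to $\bar B$. In the category of smooth $k$-representations of $\bar B$:*

1. *$\mathrm{Ext}^i(k,Y)$ is $k$ if $(i,\theta)=(0,1)$, and is zero otherwise.*
2. *$\mathrm{Ext}^i(\mathcal S,Y)$ is $k$ if $(i,\theta)=(1,\omega)$, and is zero otherwise.*

*Proof.* Let $H=\mathbb Z_p\rtimes\mathbb Z_p^\times$, and let $s\in\bar B$ be multiplication by $p$. The representation $\mathcal F=\text{c-Ind}_H^{\bar B}k$ has the balls in $\mathbb Q_p$ as a basis. Let $u$ send a ball to the next larger ball containing it. Let $v$ send a ball to the sum of its $p$ maximal proper sub-balls. There are exact sequences
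$$0\to\mathcal F\xrightarrow{1-u}\mathcal F\to k\to0,\qquad 0\to\mathcal F\xrightarrow{1-v}\mathcal F\to\mathcal S\to0 .$$
The first is the chain complex of the tree of balls. For the second, injectivity follows by considering balls of smallest radius. Exactness in the middle follows by subdividing into balls of equal radius.

We have $\mathrm{Ext}^i(\mathcal F,Y)=H^i(H,Y)$. On this group, $u$ induces conjugation by $s^{-1}$ followed by restriction. The map $v$ induces conjugation by $s$ followed by corestriction.

Every twist of $Y$ by a character is acyclic for $\mathbb Z_p^\times$. So Hochschild–Serre gives $H^i(H,Y)=0$ for $i\ge2$, and
$$H^0(H,Y)=Y^{\mathbb Z_p^\times},\qquad H^1(H,Y)=\mathrm{Hom}(\mathbb Z_p,Y)^{\mathbb Z_p^\times}=(Y\otimes\omega^{-1})^{\mathbb Z_p^\times}.$$
The last identification is evaluation at $1$.

On $H^0$, the map $u$ acts as $s^{-1}$, and $v$ acts as $ps=0$. On $H^1$, the map $u$ acts as $0$, because a homomorphism $p^{-1}\mathbb Z_p\to Y$ kills $\mathbb Z_p$. The map $v$ acts on $H^1$ as $s$, because the transfer $\mathbb Z_p\to p\mathbb Z_p$ is multiplication by $p$ and $\omega(p)=1$.

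It remains to observe that $1-s$ is surjective on $Y^{\mathbb Z_p^\times}$, with kernel $k$ if $\theta=1$ and kernel $0$ otherwise. Indeed, this space is zero if $\theta$ is ramified. Otherwise it is $C^\infty(\mathbb Z_p,k)$, and $s$ acts as $\theta(p)$ times translation by $1$. Translation minus the identity is locally nilpotent and surjective, and its kernel is the constants.

Apply this observation to $\theta$ and $\theta\omega^{-1}$, and use the two long exact sequences. ∎

For each $\eta\in\Sigma$, choose a lift $\tilde\eta:T\to\mathcal O^\times$ with $\tilde\eta|_Z=\zeta$. This is possible because $T\cong Z\times\mathbb Q_p^\times$. Put
$$I=\bigoplus_{\eta\in\Sigma}\tilde\eta\otimes C^\infty(\Delta,L/\mathcal O),\qquad M=(\mathrm{Ind}_B^GI)^\vee .$$
Then $M$ is an $\mathcal O$-torsion free object of $\mathfrak C$.

**Proposition 6.2.** *There is an exact sequence $0\to P'\to P''\to M\to0$.*

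*Proof.* Work first over $k$, with fixed central character. By (P5), Ext groups of locally finite representations can be computed in the smooth category. Frobenius reciprocity gives
$$\mathrm{Ext}^i_G(\pi,\mathrm{Ind}_B^GI[\varpi])=\mathrm{Ext}^i_B(\pi,I[\varpi]).$$

The Bruhat decomposition gives an exact sequence of $B$-representations
$$0\to\mathcal S\otimes\eta^w\to\mathrm{Ind}_B^G\eta\to\eta\to0,$$
where $\eta^w$ is $\eta$ with its two factors swapped. The representation $\mathrm{Ind}_B^G\eta$ is reducible exactly when $\eta=\delta\otimes\delta$. Its constituents $\delta\circ\det$ and $\mathrm{Sp}\otimes\delta\circ\det$ then restrict to $\eta$ and $\mathcal S\otimes\eta$.

The set $\Sigma$ is stable under $\eta\mapsto\eta^w\cdot(\omega\otimes\omega^{-1})$. So Lemma 6.1 gives the following dimensions of $\mathrm{Ext}^i_G(\pi,\mathrm{Ind}_B^GI[\varpi])$.

| $\pi\in\mathfrak B$ | $i=0$ | $i=1$ | $i\ge2$ |
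|---|---|---|---|
| character | 1 | 0 | 0 |
| twist of Sp | 0 | 1 | 0 |
| irreducible principal series | 1 | 1 | 0 |

These are the multiplicities in the minimal injective resolution. Dualising that resolution gives
$$0\to P'/\varpi\to P''/\varpi\to M/\varpi\to0 .$$

Lift the last map to $P''\to M$. The lift is surjective by Nakayama's lemma; let $Q$ be its kernel. Since $M$ is $\mathcal O$-torsion free, $Q/\varpi\cong P'/\varpi$. Lift this to a surjection $P'\to Q$. Since $Q$ is $\mathcal O$-torsion free, the kernel of this surjection vanishes modulo $\varpi$, and so is zero. ∎

## 7. Proof of Theorem 1(c)

Put $N=\check{\mathbf V}P''$. By (P3), $N\cong\mathrm{Hom}(P',P'')$ as an $R$-module. By §5, both $E$ and $N$ are maximal Cohen–Macaulay over the normal domain $R$, hence reflexive. The dual $E^\dagger$ is reflexive too. So each of these three modules is the intersection of its localisations at height one primes.

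Proposition 6.2 gives an exact sequence of left $E$-modules
$$0\to E\to N\to\check{\mathbf V}M\to0.\tag{4}$$

**The cokernel.** The ring $\Omega=\prod_{\eta\in\Sigma}\mathcal O[[\Delta]]$ acts on $I$ by translation, and $I^\vee$ is free of rank one over it. Hence the functor
$$Q\longmapsto Q\otimes_\Omega M=\big(\mathrm{Ind}_B^G\mathrm{Hom}_\Omega(Q,I)\big)^\vee$$
is exact on finitely generated $\Omega$-modules. By (P1), the functor $Q\mapsto Q\otimes_\Omega\check{\mathbf V}M$ is also exact, and it sends each residue field of $\Omega$ to a one-dimensional space.

By topological Nakayama and flatness, $\check{\mathbf V}M$ is therefore free of rank one over $\Omega$. The action of $E$ commutes with that of $\Omega$, so it is given by a ring homomorphism
$$E^{\rm ab}\to\Omega .$$
This homomorphism is finite, by (4).

In particular, $N/E$ is killed by $\mathfrak c$, so it is $R$-torsion by Lemma 4.1. Thus (4) identifies $N$ with a left $E$-submodule of $E_{\mathcal K}$ satisfying $E\subset N$ and $\mathfrak cN\subset E$.

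**The equality $N=E^\dagger$.** Let $\mathfrak p$ be a height one prime of $R$. In the notation of Lemma 4.2, $\Pi N_V\subset E_V$. Hence $N_{\mathfrak p}\subset E^\dagger_{\mathfrak p}$.

The same lemma gives $E_V^\dagger/E_V\cong E^{\rm ab}_V$ as left modules. So $(E^\dagger/E)_{\mathfrak p}$ is free of rank one over $E^{\rm ab}_{\mathfrak p}$. This ring is the product of the fields $E^{\rm ab}_{\mathfrak q}$, for the minimal primes $\mathfrak q$ of $E^{\rm ab}$ above $\mathfrak p$.

Every minimal prime $\mathfrak q$ of $E^{\rm ab}$ has dimension $3$, and so lies over a height one prime of $R$. Since $N/E\cong\Omega$, we obtain
$$\dim_{E^{\rm ab}_{\mathfrak q}}\Omega_{\mathfrak q}\le1\tag{5}$$
for every such $\mathfrak q$. It suffices to prove that equality always holds in (5).

By Lemma 4.1, the rings $\Omega$ and $E^{\rm ab}$ are abstractly isomorphic. They therefore have the same number of minimal primes, all of dimension $3$. As $E^{\rm ab}\to\Omega$ is finite, minimal primes of $\Omega$ contract to minimal primes of $E^{\rm ab}$. By (5), this contraction map is injective. It is therefore bijective, and equality holds in (5).

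Thus $N_{\mathfrak p}=E^\dagger_{\mathfrak p}$ for all $\mathfrak p$ of height one. By reflexivity, $N=E^\dagger$.

**The endomorphism ring.** Every indecomposable summand of $P'\oplus P''$ is a summand of $P$. So (P3) gives
$$\mathrm{End}(P'\oplus P'')\cong\mathrm{End}_E(E\oplus E^\dagger).$$
Homomorphisms between the left modules $E$ and $E^\dagger$ are right multiplications by elements of $E_{\mathcal K}$. Clearly $\mathrm{Hom}_E(E,E)=E$ and $\mathrm{Hom}_E(E,E^\dagger)=E^\dagger$. Reflexivity and Lemma 4.2 give
$$\{x:E^\dagger x\subset E^\dagger\}=\bigcap_{\mathfrak p}E_{\mathfrak p}=E,\qquad\{x:E^\dagger x\subset E\}=\bigcap_{\mathfrak p}\mathfrak c_{\mathfrak p}=\mathfrak c,$$
where $\mathfrak p$ runs over the height one primes. The last equality holds because the reduced ring $E^{\rm ab}$ embeds in $\prod_{\mathfrak p}E^{\rm ab}_{\mathfrak p}$.

Letting matrices act on row vectors, we obtain $\mathrm{End}(P'\oplus P'')^{\rm op}\cong\mathcal E$. Finally, every $P_\pi$ occurs in $P'\oplus P''$, so this object is a projective generator of $\mathfrak C$. Hence $\mathcal E^{\rm op}$ is Morita equivalent to $E_{\mathfrak B}$, which gives the stated equivalence of categories. ∎
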